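\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\DD{{\mathbb D}}
\def\cS{{\cal S}}
\def\ve{{\varepsilon}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\a{{\alpha}}
\def\b{{\beta}}
\def\d{{\delta}}
\def\z{{\zeta}}
\def\s{{\sigma}}
\def\t{{\tau}}
\def\th{{\theta}}
\def\l{{\lambda}}
\def\o{{\omega}}
\def\k{{\kappa}}
\def\G{{\Gamma}}
\def\q{\quad}
\def\pd{\partial}
\def\sse{\subseteq}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\cp{\operatorname{cap}}
\def\dist{\operatorname{dist}}

\begin{document}

\begin{center}
\LARGE\textbf{Hastings--Levitov Aggregation from an Arbitrary Seed}

\vspace{0.2in}
\small Claude. Autonomous unpublished manuscript
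\end{center}

\begin{abstract}
Hastings and Levitov proposed, as the macroscopic law of their planar growth models, the Loewner--Kufarev equation driven by the measure $|\Phi_t'(e^{i\th})|^{-\z}d\th/(2\pi)$. We solve this equation, and derive it from regularized aggregation, for all $\z\in[0,1]$ and from every compact connected seed. There is a smallest solution. It exists for all time, agrees with any classical solution, and defines a contraction semigroup on Green functions. The random clusters converge to it in the small-particle limit, uniformly in the seed and in the shape of the particles. For $\z>0$ every seed becomes round. At the critical value $\z=1$, which includes the continuum Eden model, the limit obeys Huygens' principle.
\end{abstract}

\section{Introduction}
By a {\em cluster} we mean a compact connected set $K\sse\C$, with more than one point, whose complement $D$ in $\C\cup\{\infty\}$ is connected. Write $\DD$ for the closed unit disc and $\Delta$ for its complement. A cluster is encoded by the conformal isomorphism $\Phi:\Delta\to D$ such that $\Phi(z)=e^\t z+O(1)$ at $\infty$, with $\t\in\R$. We call $\t=\cp(K)$ the capacity of $K$. Set $\G=\Phi^{-1}$ and define
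$$
g=\log|\G|\q\text{on $D$},\qquad g=0\q\text{on $K$}.
$$
This is the {\em Green function} of $K$. It is continuous and subharmonic on $\C$, and its Laplacian is $2\pi$ times the harmonic measure from $\infty$. For a family of clusters $K_t$ we write $\Phi_t,\G_t,g_t,\t_t$ for the corresponding objects.

Fix $\Lambda\ge1$ and a measurable family of {\em particles} $P_a\sse\Delta$, $a>0$, such that $\DD\cup P_a$ is a cluster of capacity $a$ and
$$
P_a\sse\{z:|z-1|\le\Lambda\sqrt a\}\q\text{for $a\le1$}.
$$
Slits and tangent discs are examples. Fix also $\a,\eta\in\R$ and $c,\s>0$. The process ALE$(\a,\eta)$ with {\em seed} $K_0$ is the continuous-time Markov chain $(K_t:t\ge0)$ which jumps from $K$ to $K\cup\Phi(e^{i\th}P_{a(\th)})$ at rate $r(\th)d\th/(2\pi)$, where
\begin{equation}\label{MODEL}
a(\th)=c|\Phi'(e^{\s+i\th})|^{-\a},\qquad r(\th)=c^{-1}|\Phi'(e^{\s+i\th})|^{-\eta}.
\end{equation}
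The case $\eta=0$ is the Hastings--Levitov model HL$(\a)$, regularized at scale $\s$. The cases $(\a,\eta)=(2,-1)$ and $(2,0)$ are continuum versions of the Eden model and of diffusion limited aggregation.

Capacity is added near $e^{i\th}$ at mean rate $|\Phi'(e^{\s+i\th})|^{-\z}$, where $\z=\a+\eta$. On letting $c$ and $\s$ tend to $0$ we arrive formally at the equation of Hastings and Levitov \cite{HL},
\begin{equation}\label{LK}
\pd_t\Phi_t(z)=z\Phi_t'(z)\frac1{2\pi}\int_0^{2\pi}\frac{z+e^{i\th}}{z-e^{i\th}}|\Phi_t'(e^{i\th})|^{-\z}d\th.
\end{equation}
For a smooth boundary, this prescribes the normal velocity $|\nabla g_t|^{\z-1}$. Hastings and Levitov predicted that growth is stable up to $\z=1$ and turbulent beyond. The rigorous work on the stable phase has concerned clusters which start as discs and stay close to discs. We treat the fully non-linear problem. For $\z\in[0,1]$ and an arbitrary seed, we construct a global solution of \eqref{LK} and show that it is the limit of the aggregation process.

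An arbitrary seed provides no smooth solution around which to linearize, and we know of no monotone coupling for the particle dynamics. We use instead two inequalities. The first is the subharmonicity of $|\Phi'|^{-\z}$. It implies that the level lines of $g_t$ advance at least as fast as \eqref{LK} demands, so any approximate solution supplies smooth barriers. The second is a converse, which holds only at points where the cluster can be touched from outside by a disc. These are the only points at which a barrier could be crossed.

The results are stated in Section \ref{SR}. Section \ref{SBE} collects some distortion estimates and the first inequality. Section \ref{FLA} contains all the probability, and reduces the problem to a deterministic one. The second inequality is proved in Section \ref{EXP}. In Section \ref{COMP} we construct the limit and prove convergence, and in Section \ref{LIM} we show that the limit satisfies \eqref{LK}.

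\section{Review of related work}
Hastings and Levitov \cite{HL} introduced their models as off-lattice counterparts of the Eden model \cite{Eden}, diffusion limited aggregation \cite{WS} and dielectric breakdown \cite{NPW}. For $\z=2$, equation \eqref{LK} is the ill-posed Hele-Shaw problem discussed by Shraiman and Bensimon \cite{SB}. Carleson and Makarov \cite{CM} and Rohde and Zinsmeister \cite{RZ} obtained growth estimates for related regularized models.

When $\a=\eta=0$ the maps which add the particles are independent and the limit equation is linear. Norris and Turner \cite{NT} proved that the cluster then converges to a disc and that its branching structure is described by the Brownian web. Silvestri \cite{Sil} found the fluctuations, and Berestycki, Guskov and Viklund \cite{BGV} studied large deviations. Johansson Viklund, Sola and Turner \cite{JST12} obtained limits other than discs by prescribing a non-uniform law for the angles, still without feedback from the cluster.

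The regularization in \eqref{MODEL} comes from \cite{JST15} and the two-parameter family from \cite{STV}. The closest work to ours is that of Norris, Silvestri and Turner \cite{NST1,NST2}. For $\z\le1$ and $K_0=\DD$, they show that the cluster stays close to a disc, provided $\s\ge c^{1/2-\gamma}$ if $\z<1$, or $\s\ge c^{1/5-\gamma}$ if $\z=1$, for some $\gamma>0$. They also identify the Gaussian fluctuations. Their method is to linearize \eqref{LK} around the disc. In \cite{NST2} they point out, following Sola, the lack of a mathematical theory for \eqref{LK} when $\z\ne2$, and they report a short-time result of McEnteggart for holomorphic data. They ask whether the equation has a theory of existence, uniqueness and stability for $\z\le1$, and whether it can be derived from the particle models. These are the questions addressed here.

Free boundary problems of Hele-Shaw type with a comparison principle have been treated by viscosity methods by Kim \cite{Kim}, by Chang-Lara, Guillen and Schwab \cite{CGS} and by Turanova and Zhang \cite{TZ}. Our problem has the additional features that the velocity is infinite where $\nabla g$ vanishes, and that the approximating dynamics are not known to be monotone. We use no results from that theory, but we borrow several ideas from it and from neighbouring fields. These are Perron's method, the proof of convergence by comparison with test functions \cite{BS}, the smoothing of one-sided solutions to get a rate \cite{Kry}, and the use of a time dilation to get regularity \cite{BC}. The idea of following the images $\G_t(x)$ of fixed points by martingale estimates is taken from \cite{NT}.

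\section{Statement of results}\label{SR}
Write $\|\cdot\|$ for the uniform norm on $\C$, and write
$$
\Pi(z,\th)=\frac{|z|^2-1}{|z-e^{i\th}|^2},\qquad \Pi[\nu](z)=\frac1{2\pi}\int_0^{2\pi}\Pi(z,\th)\nu(\th)d\th
$$
for the Poisson kernel and the Poisson integral in $\Delta$. A {\em chain} is an increasing family of clusters $(K_t)$ such that $t\mapsto g_t$ is continuous in $\|\cdot\|$. A chain is a {\em solution} of \eqref{LK} if $|\Phi_t'|^{-\z}$ is bounded on $\Delta$ for each $t>0$ and if, for all $t_1<t_2$ and $x\notin K_{t_2}$,
\begin{equation}\label{SOL}
g_{t_1}(x)-g_{t_2}(x)=\int_{t_1}^{t_2}\Pi\big[|\Phi_t'|^{-\z}\big](\G_t(x))dt.
\end{equation}
Boundary values here are non-tangential limits. Since $\Phi_t(\G_t(x))=x$, this is the integrated form of \eqref{LK}. A solution on $[0,T]$ is {\em classical} if $\log|\Phi_t'|$ is H\"older continuous on $\{1<|z|\le2\}$, uniformly in $t\le T$.

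\begin{theorem}\label{EXIST}
Let $\z\in[0,1]$ and let $K_0$ be any cluster. There is a solution $(K_t^*:t\ge0)$ of \eqref{LK} starting from $K_0$ such that $K_t^*\sse K_t$ for every other such solution. Every classical solution starting from $K_0$ coincides with $(K_t^*)$ on its interval of existence.
\end{theorem}

We call $(K_t^*)$ the {\em minimal solution} and write $g_t^*$ for its Green function. Our main result is that this solution is the small-particle limit. By scaling, there is no loss in taking $\cp(K_0)=0$.

\begin{theorem}\label{MAIN}
There is an absolute constant $C<\infty$ with the following property. Suppose that $\z=\a+\eta\in[0,1]$ and $T\in(0,\infty)$. There is an $\ve_0=\ve_0(\a,\eta,\Lambda,T)>0$ such that, whenever
\begin{equation}\label{PAR}
\ve\le\ve_0,\qquad e^{-1/\ve}\le\s\le\ve^4,\qquad c\le\ve^{15}\s^{2+|\a|},
\end{equation}
the process {\rm ALE}$(\a,\eta)$, started from any seed of capacity $0$, satisfies
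$$
\mathbb P\Big(\sup_{t\le T}\|g_t-g_t^*\|\le C(1+T)\ve\Big)\ge1-e^{-1/\ve}.
$$
\end{theorem}

Uniform convergence of Green functions implies convergence of the clusters in the sense of Carath\'eodory, and weak convergence of their harmonic measures. Thus there is convergence whenever $\s\to0$ with $c\le\s^{2+|\a|}(\log(1/\s))^{-15}$. If $\s\ge c^{1/(2+|\a|)-\gamma}$ for some $\gamma>0$, then $\ve$ can be taken to be a power of $\s$. When $\eta=0$ the total jump rate is $1/c$, so the regularized HL$(\a)$ cluster with $n$ particles is close to $K^*_{cn}$.

The largest particle which a seed of capacity $0$ can call for has diameter of order $(c\s^{-|\a|})^{1/2}$. So the last condition in \eqref{PAR} asks only that all particles be smaller than the regularization scale, by a power of $\ve$. We have not tried to optimize this power. For $\z=1$ and $|\a|<3$ the resulting range of $\s$ is wider than that of \cite{NST2}, even for the disc. For $\z<1$ and $\a\ne0$ it is narrower, and the error bounds of \cite{NST2} for the disc are sharper than ours.

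The limit dynamics have the following stability properties.

\begin{theorem}\label{PROP}
Let $\z\in[0,1]$.
\begin{itemize}
\item[\rm(a)] The maps $K_0\mapsto K_t^*$ form a semigroup and preserve inclusion. For any two seeds $K_0,\tilde K_0$ and all $t\ge0$, we have $\|g_t^*-\tilde g_t^*\|\le\|g_0-\tilde g_0\|$.
\item[\rm(b)] If $\z=1$, then $K_t^*$ is the union of $\{x:\dist(x,K_0)\le t\}$ with the bounded components of its complement.
\item[\rm(c)] If $\z>0$ and $0\in K_0$, there is a constant $C(K_0,\z)<\infty$ such that, for all large $t$,
$$
(1-C/t)\DD\sse(\z t)^{-1/\z}K_t^*\sse(1+C/t)\DD.
$$
\end{itemize}
\end{theorem}

By (b), regularized HL$(1)$ and the continuum Eden model both converge to growth at unit normal speed, with enclosed regions filled in at once. This confirms, at the macroscopic level, the identification of these models made in \cite{HL}.

For $\z>1$, the $k$th mode of the linearization at the disc grows at a rate of order $(\z-1)k$, see \cite{NST2}, so nothing like (a) can be expected. We prove nothing for that range, or for the unregularized model $\s=0$. We also leave open whether the minimal solution is smooth for $\z<1$, and whether it is the only solution in the sense of \eqref{SOL}. Note finally that closeness of Green functions does not exclude cavities of small harmonic measure.

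\section{Some basic estimates}\label{SBE}
From now on $\z\in[0,1]$. The letter $C$, and the constants implicit in $O(\cdot)$, are absolute unless we say otherwise. We write $B(x,r)$ for an open disc and $\nabla^2$ for the Hessian.

Given a cluster $K$ of capacity $\t$, set $f(w)=\Phi(e^w)$ for $\re w>0$. Then
$$
g(f(w))=\re w,\qquad|\nabla g(f(w))|=1/|f'(w)|,\qquad|\nabla g|=e^{-g}|\G'|.
$$
The diameter of $K$ is at most $4e^\t$. For $b>0$, the set $\{g\le b\}$ is a cluster of capacity $\t+b$, with Green function $(g-b)^+$. If $g'$ is another Green function and $s>0$, then, by the maximum principle in $\{g>s\}$,
\begin{equation}\label{MP}
g'\le b\text{ on }\{g\le s\}\q\Longrightarrow\q g'-b\le(g-s)^+\text{ on $\C$}.
\end{equation}
Primes on $g$ and $K$ will never denote derivatives.

We use Koebe's theorems in the following forms, see \cite{Pom}. If $F$ is univalent on $B(w,r)$, then $|F''(w)/F'(w)|\le4/r$ and the image of $F$ contains $B(F(w),r|F'(w)|/4)$. If $F$ is univalent on the right half-plane, then $|F'(\xi)|/\xi$ is non-increasing in $\xi>0$.

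\begin{lemma}\label{DIST}
The following hold for any cluster.
\begin{itemize}
\item[\rm(a)] The function $y\mapsto|f'(y+i\th)|/\sinh y$ is non-increasing, with limit $2e^\t$. Also $|f''(w)/f'(w)|\le4/\re w$ for $\re w\le1$.
\item[\rm(b)] We have $1-|z|^{-2}\le e^{-\t}|\Phi'(z)|\le(1-|z|^{-2})^{-1}$.
\item[\rm(c)] If $\t\ge0$, then $|g(x)-g(x')|\le\sqrt{|x-x'|}$.
\item[\rm(d)] Suppose $0<g(x)\le1$ and set $a=|\nabla g(x)|$. Then $g$ is harmonic on $B(x,g(x)/(8a))$ and $|\nabla^2g|\le Ca^2/g(x)$ there. If $g'$ is the Green function of a cluster contained in $K$, then
$$
|\nabla g'(x)-\nabla g(x)|\le8a(g'(x)-g(x))/g(x).
$$
\end{itemize}
\end{lemma}
\begin{proof}
The function $f$ is univalent on the half-strip $\{\re w>0,|\im w-\th|<\pi\}$, which is mapped onto the right half-plane by $\xi=\sinh((w-i\th)/2)$. Koebe's theorems give (a), and hence the lower bound in (b). The upper bound follows from the area theorem and the Cauchy--Schwarz inequality. By (a), $|\nabla\cosh g|\le e^{-\t}/2$ on $D$, which gives (c), because $\cosh u-\cosh v\ge(u-v)^2/2$ for $u\ge v\ge0$. For (d), note that $B(x,g(x)/(4a))\sse D$, and apply the interior estimates for non-negative harmonic functions to $g$ and to $g'-g$.
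\end{proof}

The next estimate, which is a variant of one in \cite[Section 4]{NT}, gives the effect of a single particle.

\begin{lemma}\label{ONE}
Suppose that $\DD\cup P$ is a cluster of capacity $a$ and Green function $g$, with $P\sse\{|z-1|\le\d\}$. If $C\d\le r\le1$ and $|z|\ge e^r$, then
$$
\log|z|-g(z)=a\Pi(z,0)(1+O(\d/r)).
$$
\end{lemma}
\begin{proof}
The left side is bounded and superharmonic on $\Delta$, vanishes on the unit circle, and is harmonic off $\bar P$. So it equals $\int G(z,w)m(dw)$ for a positive measure $m$ on $\bar P\cap\Delta$, where
$$
G(z,w)=\tfrac12\log(1+X),\qquad X=\frac{(|z|^2-1)(|w|^2-1)}{|z-w|^2}.
$$
On letting $z\to\infty$ we find $a=\int\log|w|\,m(dw)$. Now $\Pi(z,0)\le C/r$ and, for $w\in\bar P\cap\Delta$,
$$
X=2\Pi(z,0)\log|w|\,(1+O(\d/r))=O(\d/r).
$$
The result follows on integrating.
\end{proof}

Accordingly, the mean rate of decrease of $g(x)$ in the aggregation process is close to
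$$
H(x)=\frac1{2\pi}\int_0^{2\pi}\Pi(\G(x),\th)|\Phi'(e^{\s+i\th})|^{-\z}d\th.
$$
This is a positive harmonic function on $D$. The first of our two inequalities is a lower bound for it.

\begin{lemma}\label{JEN}
For $x\in D$ we have $H(x)\ge(1+\s/g(x))^{-1}|\nabla g(x)|^\z$. If $\t\ge0$ and $\s\le1/2$, then $H\le1/\s$.
\end{lemma}
\begin{proof}
The function $z\mapsto|\Phi'(e^\s z)|^{-\z}$ is subharmonic on $\Delta$, so $H(x)\ge|\Phi'(e^\s\G(x))|^{-\z}$. Write $x=f(w)$ and $y=\re w$. By Lemma \ref{DIST}(a),
$$
|\Phi'(e^{\s+w})|\le e^{-\s}|f'(w+\s)|\le\frac{1-e^{-2(y+\s)}}{1-e^{-2y}}|f'(w)|\le\Big(1+\frac\s y\Big)|f'(w)|.
$$
This gives the lower bound. The upper bound follows from Lemma \ref{DIST}(b).
\end{proof}

\section{Fluid limit analysis for the Green function}\label{FLA}
Until the last part of Section \ref{LIM} we assume that $0\in K_0$ and $\cp(K_0)=0$. We assume also that $\ve$ is less than a small absolute constant and that $e^{-1/\ve}\le\s\le\ve^4$. Set
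$$
s=\ve^4\s,\qquad\o=\ve^2s,\qquad\b=\ve^3s.
$$
We shall observe the cluster at the level $g=s$, which lies above the scale of the particles and below the scale of the regularization. Note that $\log(1/s)\le2/\ve$.

Let $(K_t:t\le T)$ be an increasing family of clusters starting from $K_0$, with $t\mapsto g_t$ right-continuous in $\|\cdot\|$. Write $H_t$ for the function $H$ associated to $K_t$. We call $(K_t)$ an {\em approximate solution} on $[0,T]$ if
\begin{equation}\label{APP}
|g_{t_1}(x)-g_{t_2}(x)-I|\le\ve I+\b,\qquad I=\int_{t_1}^{t_2}H_t(x)dt,
\end{equation}
whenever $0\le t_1<t_2\le T$ and $g_{t_2}(x)\le1$ and $g_t(x)\ge s$ for all $t<t_2$.

\begin{proposition}\label{FLUID}
Let $T,R\in(0,\infty)$ and, for the process {\rm ALE}$(\a,\eta)$, set $T_R=T\wedge\inf\{t:\t_t>R\}$. Assume \eqref{PAR}, with $\ve_0$ sufficiently small in terms of $\a,\eta,\Lambda,T,R$. Then, with probability at least $1-e^{-1/\ve}$, the process is an approximate solution on $[0,T_R]$.
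\end{proposition}
\begin{proof}
By Lemma \ref{DIST}(b), up to time $T_R$ the jump rate is bounded and every particle has capacity at most $C(\a,R)c\s^{-|\a|}$. Set $\d=\ve^7\s=\ve^3s$. For $\ve_0$ small, every particle then has capacity at most $\d^2$ and lies within $\d$ of its attachment point on the unit circle. In particular $\t_{T_R}\le R+1$.

Fix $x\in\C$ and set
$$
T(x)=T_R\wedge\inf\{t:g_t(x)<s/2\},\qquad X_t=g_0(x)-g_{t\wedge T(x)}(x).
$$
By Lemma \ref{ONE}, $X$ is an increasing pure jump process whose jumps are at most $J=C\d^2/s=C\ve^6s$. By the same lemma and \eqref{MODEL}, its compensator $A$ has density $(1+O(\ve^3))H_t(x)$ on $[0,T(x))$. Set $\mu=\ve/(4J)$. For $0\le u\le J$ we have $e^{\mu u}-1\le(1+\ve/4)\mu u$ and $1-e^{-\mu u}\ge(1-\ve/4)\mu u$. Hence
$$
\exp\{\mu X_t-\mu(1+\ve/4)A_t\}\q\text{and}\q\exp\{\mu(1-\ve/4)A_t-\mu X_t\}
$$
are supermartingales. Fix $t_1$. By the maximal inequality, off an event of probability at most $2e^{-\mu\b/4}\le2e^{-1/(C\ve^2)}$, we have for all $t\ge t_1$
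\begin{equation}\label{GRID}
|(X_t-X_{t_1})-(A_t-A_{t_1})|\le(\ve/4)(A_t-A_{t_1})+\b/4.
\end{equation}
Apply this with $t_1$ in a grid of mesh $\b\s/8$ in $[0,T]$, and with $x$ in a grid of mesh $\b^2/64$ in $B(0,4e^{R+2}+1)$. The number of pairs is at most $C(T,R)e^{C/\ve}$. So \eqref{GRID} holds for all of them, with probability at least $1-e^{-1/\ve}$.

On this event, let $x$ and $t_1<t_2\le T_R$ be as in the definition of an approximate solution. Then $|x|\le4e^{R+2}$. Let $x'$ be the nearest grid point. By Lemma \ref{DIST}(c), $|g_t(x)-g_t(x')|\le\b/8$ for all $t$, so $T(x')\ge t_2$. For $t<t_2$ the disc $B(x,s^2)$ is disjoint from $K_t$, so $H_t(x')=(1+O(\ve^6))H_t(x)$ by Harnack's inequality. Since $H_t\le1/\s$, moving $t_1$ to a neighbouring grid time changes $I$ by at most $\b/8$. The upper bound in \eqref{APP} now follows from \eqref{GRID} at the preceding grid time. The lower bound follows from \eqref{GRID} at the next grid time, and is trivial if that time exceeds $t_2$.
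\end{proof}

\section{Harmonic measure at exposed points}\label{EXP}
In general $H(x)$ can be much larger than $|\nabla g(x)|^\z$. We show that this cannot happen near a point where $\{g\le s\}$ is touched from outside by a disc. The reason is that the distance from the centre of the disc gives rise to a non-negative harmonic function which nearly vanishes at that point.

\begin{lemma}\label{TOUCH}
Let $K$ be a cluster and suppose that $s\le g(x)\le s+\o$. Suppose that $x$ lies on the boundary of an open disc $B\sse\{g>s\}$, and that $g\ge s+\ve/4$ at the centre of $B$. Then
$$
H(x)\le(1+C\ve)|\nabla g(x)|^\z.
$$
\end{lemma}
\begin{proof}
Set $d=\ve/4$ and $A=1/|\nabla g(x)|$. By moving the centre towards $x$, we reduce to the case where $B=B(x_c,\rho)$ with $g(x_c)=s+d$. Since $B$ is disjoint from $K$ and $g(x_c)\le1$, we have $\rho\le Ce^\t$. By Lemma \ref{DIST}(d),
$$
|\nabla g(x')|\le A^{-1}(1+C|x'-x|/(sA))\q\text{for $x'\in B(x,sA/8)$}.
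$$
So $g\le Cs<d$ on this disc, and $\rho\ge sA/8$. Let $x_1$ be the point of $[x,x_c]$ at distance $\ve sA$ from $x$. On lifting $[x,x_1]$ by $f$, we can write $x=f(w_0)$ and $x_1=f(s+y_1+i\th_1)$, where
$$
0<y_1\le(1+C\ve)\ve s,\qquad|\th_1-\im w_0|\le C\ve s.
$$

Set $z_c=e^{-s}\G(x_c)$, so that $|z_c|=e^d$, and define
$$
k(w)=\log\frac{|f(s+w)-x_c|}\rho,\qquad E(w)=\log\left|\frac{1-\bar z_ce^w}{e^w-z_c}\right|-\re w.
$$
Consider $u=k+E$ as a function of $z=e^w$. The singularities at $z_c$ and at $\infty$ cancel, so $u$ is harmonic on $\Delta$. On the unit circle, $E=0$ and $k\ge0$. So $u$ is the Poisson integral of a non-negative function. We now restrict $k,E,u$ to the line $w=y+i\th_1$ and regard them as functions of $y$. Since $\Pi(e^{y+i\th_1},\th)=\sinh y/(\cosh y-\cos(\th-\th_1))$, the ratio $u(y)/\sinh y$ is non-negative and non-increasing. Hence
\begin{equation}\label{HAR}
u'(y)\le u(y)\coth y\le u(y_1)\frac{\cosh y}{\sinh y_1},\qquad y\ge y_1.
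\end{equation}

The function $E$ is harmonic and bounded by $C$ on the strip $\{|\re w|\le d/2\}$, and is odd in $\re w$. So $|E'(0)|\le C/\ve$ and $E'(y)=E'(0)+O(y^2/\ve^3)$ for $|y|\le\ve/16$. Therefore, for $y_1\le y\le\ve/16$,
$$
|E(y)|\le\frac{Cy}\ve,\qquad\left|E'(y)-E(y_1)\frac{\cosh y}{\sinh y_1}\right|\le\frac{Cy^2}{\ve^3}.
$$
Also $-k(y_1)=-\log(1-\ve sA/\rho)\ge\ve sA/\rho$. Since $-k(y_1)\le E(y_1)\le Cs$, we get
\begin{equation}\label{AUP}
A\le C\rho/\ve\le Ce^\t/\ve.
\end{equation}
From \eqref{HAR} we get, for $y_1\le y\le\ve/16$,
$$
-k'(y)\ge(1-C\ve)A/\rho-Cy^2/\ve^3.
$$
On the other hand, since $-k\le E$,
$$
-k'(y)\le|f'(s+y+i\th_1)|e^{-k(y)}/\rho\le(1+Cy/\ve)|f'(s+y+i\th_1)|/\rho.
$$
By Lemma \ref{DIST}(a), $\rho y\le Ce^\t y\le C|f'(s+y+i\th_1)|$. On combining these three inequalities, we obtain
\begin{equation}\label{RAY}
A\le(1+C\ve+Cy/\ve^3)|f'(s+y+i\th_1)|,\qquad y_1\le y\le\ve/16.
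\end{equation}

We claim that, for all $\th$ with $r=|\th-\th_1|\le\pi$,
\begin{equation}\label{ALL}
\frac A{|f'(\s+i\th)|}\le1+C\ve+\frac{Cr}{\ve^2\s}.
\end{equation}
For $r\le\s$, use \eqref{RAY} with $y=\s-s\le\ve^4$, together with the bound on $f''/f'$. For $\s<r\le\ve/16$, use \eqref{RAY} with $y=r-s$ and both parts of Lemma \ref{DIST}(a) to see that
$$
A\le C\ve^{-2}|f'(r+i\th_1)|\le C\ve^{-2}|f'(r+i\th)|\le C\ve^{-2}(r/\s)|f'(\s+i\th)|.
$$
For $r>\ve/16$, use \eqref{AUP} and the bound $|f'(\s+i\th)|\ge2\s e^\t$. This proves the claim.

Since $0\le\z\le1$ and $|\Phi'(e^{\s+i\th})|=e^{-\s}|f'(\s+i\th)|$, the quantity $A^\z|\Phi'(e^{\s+i\th})|^{-\z}$ also obeys the bound in \eqref{ALL}. The mean of $r$ under the probability measure $\Pi(e^{w_0},\th)d\th/(2\pi)$ is at most $Cs\log(1/s)\le Cs/\ve$. Hence $A^\z H(x)\le1+C\ve+Cs/(\ve^3\s)\le1+C\ve$.
\end{proof}

We turn this into a bound on the speed at which an approximate solution can approach a barrier. For $x\in\C$, define
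$$
t_1(x)=\inf\{t:g_t(x)\le s+\o\},\qquad t_2(x)=\inf\{t:g_t(x)\le s\}.
$$

\begin{proposition}\label{CONTACT}
There is an absolute constant $C_0$ with the following property. Let $(K_t)$ be an approximate solution on $[0,T]$ and suppose that $t_1=t_1(x)>0$ and $t_2=t_2(x)\le T$. Then $t_1<t_2$. Suppose further that $a>0$ and that, for each $t\in[t_1,t_2)$, there is a $C^2$ function $\phi_t$ on $U=B(x,\ve/a)$ such that
$$
\phi_t\le(g_t-s)^+\text{ and }|\nabla^2\phi_t|\le a^2/\ve\text{ on $U$},\qquad\phi_t(x)\ge0,\qquad\big||\nabla\phi_t(x)|-a\big|\le\ve a.
$$
Then
$$
\phi_{t_1}(x)\le(1+C_0\ve)a^\z(t_2-t_1).
$$
\end{proposition}
\begin{proof}
Apply \eqref{APP} on $[t,t_2]$ and let $t\uparrow t_1$. Since $\b=\ve\o$, we obtain
\begin{equation}\label{WIN}
(1-\ve)\o\le(1+\ve)\int_{t_1}^{t_2}H_t(x)dt,
\end{equation}
so $t_1<t_2$. For $t\in[t_1,t_2)$ we have $s<g_t(x)\le s+\o$. Set $a_1=|\nabla g_{t_1}(x)|$. By Lemma \ref{DIST}(d), $|\nabla g_t(x)|=(1+O(\ve^2))a_1$.

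Let $n_t$ be the unit vector in the direction of $\nabla\phi_t(x)$ and set $\rho=\ve/(2a)$. For $x'\in B(x+\rho n_t,\rho)$ we have $n_t\cdot(x'-x)>a|x'-x|^2/\ve$, so, by Taylor's theorem,
$$
\phi_t(x')\ge(1-\ve)a\,n_t\cdot(x'-x)-a^2|x'-x|^2/(2\ve)>0.
$$
At the centre of this disc the same estimate gives $\phi_t\ge\ve/4$. As $\phi_t\le(g_t-s)^+$, Lemma \ref{TOUCH} applies, and \eqref{WIN} gives
\begin{equation}\label{SPEED}
\o\le(1+C\ve)a_1^\z(t_2-t_1).
\end{equation}

For the rest of the proof we work at time $t_1$ and drop the subscript. Set $M=a\vee a_1$ and $x'=x+(\ve s/M)n$. By Taylor's theorem and Lemma \ref{DIST}(d),
$$
(1-2\ve)\ve s\,a/M\le\phi(x')\le g(x')-s\le\o+(1+C\ve)\ve s\,a_1/M.
$$
It follows that $a\le(1+C\ve)a_1$. Next, move from $x$ in the direction $-\nabla g(x)$ by a distance $(1+C\ve)\o/a_1$. For a suitable $C$, by Lemma \ref{DIST}(d), we reach a point of $U$ where $g\le s$ and so $\phi\le0$. Along the way $|\nabla\phi|\le(1+C\ve)a$. Hence, by \eqref{SPEED},
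$$
\phi(x)\le(1+C\ve)\o a/a_1\le(1+C\ve)a\,a_1^{\z-1}(t_2-t_1).
$$
Since $\z\le1$ and $a\le(1+C\ve)a_1$, we have $a\,a_1^{\z-1}\le(1+C\ve)a^\z$.
\end{proof}

\section{Comparison with supersolutions}\label{COMP}
Call a chain a {\em supersolution} if, for all $t_1<t_2$ and $x\notin K_{t_2}$,
\begin{equation}\label{SUP}
g_{t_1}(x)-g_{t_2}(x)\ge\int_{t_1}^{t_2}|\G_t'(x)|^\z dt.
\end{equation}
Every solution is a supersolution, because $|\Phi_t'|^{-\z}$ is bounded and subharmonic. We identify chains with their Green functions. If $(g_t)$ is a supersolution, then so is $((g_t-b)^+)$ for any $b>0$, and supersolutions may be concatenated in time.

Set $\chi(t)=t+\sqrt t$. If $g$ is the Green function of any cluster of non-negative capacity, then $((g-\chi(t))^+:t\ge0)$ is a supersolution. For, by Lemma \ref{DIST}(b), the maps of this chain satisfy $|\G_t'|\le1/(2\chi(t))$, and so $|\G_t'|^\z\le1+1/(2\sqrt t)=\chi'(t)$. In particular, any supersolution containing $K_0$ can be continued for all time.

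Write $\cS(K_0)$ for the set of supersolutions $(g_t':t\ge0)$ with $g_0'\le g_0$, and {\em define}
$$
g_t^*=\sup\{g_t':g'\in\cS(K_0)\}.
$$
We shall see that this is the minimal solution. By using the continuation just described, we find that $g_0^*=g_0$ and
\begin{equation}\label{MOD}
0\le g_t^*-g_{t+h}^*\le\chi(h).
\end{equation}
The next two propositions trap every approximate solution close to $g^*$. In them $\l=1+C_1\ve$, where $C_1$ is a sufficiently large absolute constant. We assume that $C_1\ve\le1/2$.

\begin{proposition}\label{UPPER}
Let $(g_t)$ be an approximate solution on $[0,T]$. Then $g_t\ge g^*_{\l t}-C_1\ve$ for all $t\le T$. In particular $\t_t\le\chi(2t)+1$.
\end{proposition}
\begin{proof}
Fix $g'\in\cS(K_0)$ and set $b=C_1\ve$ and $\phi_t=g'_{\l t}-b$. Say that there is {\em contact} at $(t,x)$ if $g_t(x)\le s$ and $\phi_t(x)\ge0$. At any time without contact we have $\phi_t\le(g_t-s)^+$, by \eqref{MP}. So it is enough to rule out contact.

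Suppose that contact occurs. By right-continuity and compactness it does so for a first time, at a point $x$ say. Since $\phi_t(x)$ is non-increasing, this time is $t_2=t_2(x)$. Also $g_0(x)\ge g_0'(x)\ge b>s+\o$, so $t_1=t_1(x)>0$. For $t\in[t_1,t_2)$ we have $0\le\phi_t(x)\le\o$. Set $a=|\nabla\phi_{t_1}(x)|$. By Lemma \ref{DIST}(d), applied to $g'$, we have $|\nabla\phi_t(x)|=(1+O(\o/b))a$, and $|\nabla^2\phi_t|\le Ca^2/b$ on $B(x,b/(16a))$. So, if $C_1$ is large, Proposition \ref{CONTACT} applies. But, by \eqref{SUP},
$$
\phi_{t_1}(x)\ge\phi_{t_1}(x)-\phi_{t_2}(x)\ge\l(1-\ve)a^\z(t_2-t_1),
$$
which is a contradiction for $C_1\ge C_0+3$. The bound on $\t_t$ follows from \eqref{MOD} on letting $x\to\infty$.
\end{proof}

\begin{proposition}\label{LOWER}
Let $(g_t)$ be an approximate solution on $[0,T]$, with $\ve$ sufficiently small in terms of $T>0$. Then there exists $g'\in\cS(K_0)$ such that $g_t\le g'_{t/\l}+2\ve$ for all $t\le T$.
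\end{proposition}
\begin{proof}
Choose $h\in[\ve^2\s/2,\ve^2\s]$ with $T/h$ an integer. Let $\hat g_t$ be the piecewise linear interpolation in time of the functions $g_{kh}$. Fix one of the intervals $[t_-,t_+]=[kh,(k+1)h]$. On the curve $\{g_{t_+}=s\}$ we have $g_{t_-}\le s+2h/\s+\b\le4\ve^2$, by \eqref{APP} and Lemma \ref{JEN}. So, by the maximum principle and \eqref{MP},
\begin{equation}\label{STEP}
0\le g_{t_-}-g_{t_+}\le4\ve^2\q\text{on $\C$}.
\end{equation}

For $t\in[t_-,t_+]$, set $L_t=\{\hat g_t\le\ve\}$. The function $\hat g_t$ is subharmonic, and is harmonic off $K_{t_+}$, which lies in the interior of $L_t$ by \eqref{STEP}. The complement of $L_t$ is connected by the maximum principle, and $L_t$ is connected by the minimum principle. So $L_t$ is a cluster with Green function $(\hat g_t-\ve)^+$. Write $\hat\G_t$ for its map.

Suppose $x\in\pd L_t$. For all $r\in[t_-,t_+]$ we have $g_r(x)=\ve+O(\ve^2)$. By Lemma \ref{DIST}(d), the vectors $\nabla g_r(x)$, and hence also $\nabla\hat g_t(x)$, agree up to a relative error $O(\ve)$. By Lemma \ref{DIST}(b) and the bound on $\t_r$ in Proposition \ref{UPPER}, they have length at least $\ve/C(T)$. By \eqref{APP} and Lemma \ref{JEN}, since $\b/h\le2\ve^5$,
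$$
\frac{g_{t_-}(x)-g_{t_+}(x)}h\ge(1-C\ve)|\nabla\hat g_t(x)|^\z-2\ve^5\ge\l^{-1}|\hat\G_t'(x)|^\z,
$$
provided $C_1$ is large and $\ve$ is small. Outside $L_t$, including at $\infty$, the left side is harmonic and the right side is subharmonic. So the inequality $-\l\pd_t\hat g_t\ge|\hat\G_t'|^\z$ holds everywhere outside $L_t$.

Thus $g_t'=(\hat g_{\l t}-\ve)^+$ is a supersolution on $[0,T/\l]$, which we continue for all time. It has the required properties by \eqref{STEP}.
\end{proof}

We have shown that, for $\ve$ small in terms of $T$, any approximate solution on $[0,T]$ satisfies
\begin{equation}\label{SAND}
g^*_{\l t}-C_1\ve\le g_t\le g^*_{t/\l}+2\ve,\qquad t\le T.
\end{equation}
Take $R=\chi(2T)+2$ in Proposition \ref{FLUID}. On the event obtained there, $\t_{T_R}<R$ by Proposition \ref{UPPER}, so $T_R=T$. Hence
\begin{equation}\label{ALEAPP}
\mathbb P\big(\text{ALE$(\a,\eta)$ is an approximate solution on $[0,T]$}\big)\ge1-e^{-1/\ve}
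\end{equation}
under \eqref{PAR}. In particular, approximate solutions exist for all small $\ve$, with $\s=\ve^4$ say. By \eqref{MOD} and \eqref{SAND}, they converge uniformly to $g^*$ as $\ve\to0$.

\begin{proposition}\label{MIN}
The functions $g_t^*$ are the Green functions of a supersolution $(K_t^*:t\ge0)$.
\end{proposition}
\begin{proof}
The supersolutions $g'$ of Proposition \ref{LOWER} satisfy $g_{\l t}-2\ve\le g_t'\le g_t^*$ for $t\le T/\l$. So there are $g^n\in\cS(K_0)$ with $\|g_t^n-g_t^*\|\le1/n$ for $t\le n$. Hence $g_t^*$ is continuous and subharmonic, it is harmonic where it is positive, and $g_t^*(x)-\log|x|$ is bounded near $\infty$. Set $K_t^*=\{g_t^*=0\}$, which contains $K_0$. The clusters $\{g_t^n\le1/n\}$ lie between $K_t^*$ and $\{g_t^*\le2/n\}$, so they converge to $K_t^*$ in the Hausdorff metric, and $K_t^*$ is connected. Its complement is connected by the maximum principle. So $K_t^*$ is a cluster with Green function $g_t^*$. Gradients converge off $K_t^*$, so \eqref{SUP} passes to the limit by Fatou's lemma.
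\end{proof}

We now improve \eqref{MOD} to a Lipschitz bound at positive times. This expresses that sharp tips of the seed are blunted at once. Define $S:[0,\infty)\to[0,\infty)$ by
$$
t=\int_0^{S(t)}e^{-1-4/u}du.
$$
Then $S(0)=0$ and $S'=e^{1+4/S}$, and $S(t)\le C(1+t)$.

\begin{proposition}\label{LIP}
For $0<t_1<t_2$ we have $\|g_{t_1}^*-g_{t_2}^*\|\le\int_{t_1}^{t_2}S(t)t^{-1}dt$.
\end{proposition}
\begin{proof}
We drop the stars and write $\ell_t=|\G_t'|$. Then $\log\ell_t$ is harmonic off $K_t$, with value $-\t_t\le0$ at $\infty$. Fix $t_1<t_2$ and $x\notin K_{t_2}$, and consider the function
$$
F(x')=g_{t_1}(x')-g_{t_2}(x')-\int_{t_1}^{t_2}\ell_t(x)^\z\left(1+\z\log\frac{\ell_t(x')}{\ell_t(x)}\right)dt.
$$
It is harmonic off $K_{t_2}$. It is non-negative by \eqref{SUP} and the inequality $e^u\ge1+u$. By Harnack's inequality,
$$
F(x)\ge\tanh(g_{t_2}(x)/2)F(\infty),\qquad F(\infty)\ge\left(\int_{t_1}^{t_2}\ell_t(x)^\z(\z\log\ell_t(x)-1)dt\right)^+.
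$$
Apply this on each interval of a fine partition of $[t_1,t_2]$. Since $g_t(x)$ and $\ell_t(x)$ are continuous in $t$, we obtain the following improvement of \eqref{SUP}:
\begin{equation}\label{DEF}
g_{t_1}(x)-g_{t_2}(x)\ge\int_{t_1}^{t_2}\ell_t(x)^\z\big\{1+\tanh(g_t(x)/2)(\z\log\ell_t(x)-1)^+\big\}dt.
\end{equation}

Fix $T$ and $h>0$ with $hS(T)\le1$. We claim that
$$
g_t'=(g_{t/(1+h)}-hS(t))^+
$$
is a supersolution on $[0,T]$. At a point where $g_t'(x)>0$ we have $\tanh(g_{t/(1+h)}(x)/2)\ge hS(t)/4$, and the derivative of the map associated to $g_t'$ has modulus at most $\ell=\ell_{t/(1+h)}(x)$. So, by \eqref{DEF}, it suffices to check that
$$
\frac{\ell^\z}{1+h}\Big\{1+\frac{hS}4(\z\log\ell-1)^+\Big\}+hS'\ge\ell^\z.
$$
If $\z\log\ell-1\ge4/S$, then the first term is enough. Otherwise $S'\ge\ell^\z$, and we use $(1+h)^{-1}+h\ge1$. This proves the claim.

By the definition of $g^*$, we deduce that $g_{t/(1+h)}-g_t\le hS(t)$ for $t\le T$. The proposition follows on summing over a fine partition.
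\end{proof}

Since $\log\l\le C_1\ve$, Proposition \ref{LIP} and \eqref{SAND} show that any approximate solution on $[0,T]$, with $\ve$ small in terms of $T$, satisfies
\begin{equation}\label{RATE}
\sup_{t\le T}\|g_t-g_t^*\|\le C(1+T)\ve.
\end{equation}

\section{The limit equation}\label{LIM}
It remains to show that $(K_t^*)$ is a solution, and not merely a supersolution. What has to be excluded is that oscillations of $|\Phi'|$ on small scales leave behind an excess of driving measure in the limit. We first give a local form of Proposition \ref{UPPER}.

\begin{lemma}\label{LOC}
Let $V$ be a closed disc and let $\phi$ be harmonic near $V$, with $\nabla\phi\ne0$ and $|\nabla\phi|^\z<v$ on $V$. Set $\phi_t=\phi-v(t-t_0)$. Suppose that $\phi_t<g_t^*$ on $V\times\{t_0\}$ and on $\pd V\times[t_0,t_3]$. Then $\phi_t\le g_t^*$ on $V\times[t_0,t_3]$.
\end{lemma}
\begin{proof}
By continuity there is an $m>0$ such that $\phi_t\le g_t^*-2m$ whenever $t=t_0$ or the space variable is within $m$ of $\pd V$. Take an approximate solution $(g_t)$ on $[0,t_3]$, with $\ve$ so small that $\|g_t-g_t^*\|\le m$ and $s+\o<m$. Then $\phi_t\le g_t-m$ at these same points.

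Define contact in $V\times[t_0,t_3]$ as in the proof of Proposition \ref{UPPER}. At any time without contact, $\phi_t\le(g_t-s)^+$ on $V$, by the maximum principle in $V\cap\{g_t>s\}$. Suppose that there is a first contact, at $x$. Then $\dist(x,\pd V)>m$ and $g_{t_0}(x)\ge m$. So $t_1=t_1(x)>t_0$, and the time of contact is $t_2=t_2(x)$. For $\ve$ small in terms of $\phi$ and $m$, Proposition \ref{CONTACT} applies with $a=|\nabla\phi(x)|$ and gives
$$
v(t_2-t_1)\le\phi_{t_1}(x)\le(1+C_0\ve)a^\z(t_2-t_1).
$$
This is false for small $\ve$. So there is no contact and $\phi_t\le g_t$ on $V$. Let $\ve\to0$.
\end{proof}

\begin{proposition}\label{ID}
The chain $(K_t^*)$ is a solution of \eqref{LK}, and $|(\Phi_t^*)'|^{-\z}\le S(t)/t$ on $\Delta$ for all $t>0$.
\end{proposition}
\begin{proof}
If $\z=0$, then $g_t^*=(g_0-t)^+$, which is a solution. The stated bound holds because $S'\ge1$. Assume that $\z>0$ and drop the stars.

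We use the Loewner--Kufarev theorem, see \cite[Chapter 6]{Pom} and \cite{CM}. If $t\mapsto\t_t$ is locally absolutely continuous, there is a measurable family of holomorphic functions $p_t$ on $\Delta$, with $\re p_t\ge0$ and $p_t(\infty)$ real, such that $t\mapsto\G_t(x)$ is locally absolutely continuous and satisfies $\pd_t\G_t(x)=-\G_t(x)p_t(\G_t(x))$ for almost all $t$, so long as $x\notin K_t$. By Proposition \ref{LIP} this applies on $(0,\infty)$.

We have $-\pd_tg_t=\re p_t\circ\G_t$. On applying \eqref{SUP} and Proposition \ref{LIP} at a countable dense set of points, we see that, for almost all $t$,
$$
|\Phi_t'|^{-\z}\le\re p_t\le S(t)/t\q\text{on $\Delta$}.
$$
The bound on $\Phi_t'$ extends to all $t>0$ by continuity. It follows that $\re p_t=\Pi[\nu_t]$ for a bounded function $\nu_t$, that $\Phi_t'$ has finite non-zero non-tangential limits almost everywhere, and that $\nu_t(\th)\ge|\Phi_t'(e^{i\th})|^{-\z}$ for almost all $(t,\th)$. We must prove the reverse inequality.

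Set $q_t(w)=p_t(e^w)$. Since $\nu$ is locally bounded, $q_t$ is the Poisson integral of a boundary function $q(t,\th)$ which is locally square integrable in $(t,\th)$. Fix an $L^2$-Lebesgue point $(t_0,\th_0)$ of $q$, with $t_0>0$, at which $f'_{t_0}$ has a finite non-zero non-tangential limit $A$. Almost all points are of this kind. Write $q_0=q(t_0,\th_0)$ and $\nu_0=\re q_0$, and let $x_0$ be the non-tangential limit of $f_{t_0}$ at $i\th_0$. It suffices to show that $\nu_0\le|A|^{-\z}$.

We first show that the chain looks like a plane front near $(t_0,x_0)$. Set
$$
N(r)^2=r^{-2}\int_{t_0}^{t_0+r}\int_{|\th-\th_0|\le r}|q(t,\th)-q_0|^2d\th\,dt.
$$
Then $N$ is bounded on $(0,2\pi]$ and $N(r)\to0$ as $r\to0$. Let $W$ be a compact subset of the right half-plane. Split the Poisson integral into the ranges $|\th-\th_0|\le h$ and $2^{j-1}h<|\th-\th_0|\le2^jh$, and use the Cauchy--Schwarz inequality on each. We find, as $h\to0$,
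$$
\frac1h\int_{t_0}^{t_0+h}\sup_{w\in W}|q_t(i\th_0+hw)-q_0|dt\le C(W)\sum_{j\ge0:\,2^jh\le2\pi}2^{-j/2}N(2^jh)\to0.
$$
For fixed $x$, the path $w_t=\log\G_t(x)$ solves $\dot w_t=-q_t(w_t)$. Run this equation backwards from $i\th_0+hw$ at time $t_0+hr$. Since $\re q_0\ge0$, the last estimate shows that the rescaled path stays in a compact subset of the half-plane, and that $w_{t_0}=i\th_0+h(w+rq_0)+o(h)$. Hence
$$
f_{t_0+hr}(i\th_0+hw)=x_0+Ah(w+rq_0)+o(h),
$$
uniformly for $r\in[0,1]$ and locally uniformly for $\re w>0$. Define
$$
G_r^h(y)=h^{-1}g_{t_0+hr}(x_0+Ahy),\qquad y\in\C.
$$
By Rouch\'e's theorem, $G_r^h(y)\to\re y-r\nu_0$ uniformly on compact subsets of $\{(r,y):0\le r\le1,\ \re y>r\nu_0\}$. Since $G_r^h\ge0$, it follows that
\begin{equation}\label{FLAT}
G_r^h(y)\ge(\re y-r\nu_0)^+-o(1)\q\text{uniformly in $|y|\le1$ and $r\in[0,1]$}.
\end{equation}

Suppose that $\nu_0>|A|^{-\z}$. Choose $v\in(|A|^{-\z},\nu_0)$, and then $\k\in(0,1/4)$ with $\k\le\nu_0$ and $(1-2\k)\nu_0>v$. Set
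$$
Q(y)=\re\big((1-2\k)y+\k y^2\big).
$$
For $|y|\le1$ we have $0<|\nabla Q|\le1$ and $Q(y)\le(\re y)^+$. For $|y|=1$ and $0\le r\le\k/\nu_0$ we have
$$
Q(y)\le(\re y)^+-\k\le(\re y-r\nu_0)^+.
$$
Fix $m>0$. By \eqref{FLAT}, for $h$ small, Lemma \ref{LOC} applies to the function
$$
\phi(x_0+Ahy)=h(Q(y)-m),\qquad|y|\le1,
$$
with $t_3=t_0+h\k/\nu_0$. Take its conclusion at time $t_3$ and at a real point $y\in(\k,1)$, and let $h\to0$. We obtain
$$
Q(y)-m-v\k/\nu_0\le y-\k.
$$
On letting $m\downarrow0$ and $y\downarrow\k$, this gives $(1-2\k)\nu_0\le v$, a contradiction. So \eqref{SOL} holds for $t_1>0$, and then for $t_1=0$ by continuity.
\end{proof}

We can now complete the proofs of the results in Section \ref{SR}. If $(K_t)$ is a solution or a supersolution, then so is $(x_0+rK_{t/r^\z})$, for any $x_0\in\C$ and $r>0$. So what we have proved about $g^*$ for normalized seeds extends, after rescaling, to all seeds.

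\begin{proof}[Proof of Theorem \ref{EXIST}]
By Proposition \ref{ID}, $(K_t^*)$ is a solution. Every solution from $K_0$ belongs to $\cS(K_0)$, and so contains $K_t^*$ at time $t$. For a classical solution on $[0,T]$, the integrand in \eqref{SOL} equals $H_t(x)$ up to a relative error bounded by a constant times a positive power of $\s$. So it is an approximate solution with $\ve=1/\log(1/\s)$, for all sufficiently small $\s$. By \eqref{RATE} it coincides with $(K_t^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Combine \eqref{ALEAPP} and \eqref{RATE}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PROP}]
(a) Suppose that $\tilde g_0\le g_0+b$, where $b\ge0$. Then $((\tilde g_t^*-b)^+)$ belongs to $\cS(K_0)$, so $\tilde g_t^*\le g_t^*+b$. This gives both the preservation of inclusion and the contraction estimate. Next, let $(g_t')$ be the minimal solution from $K^*_{t_0}$. The chain $(g^*_{t_0+t})$ belongs to $\cS(K^*_{t_0})$, so $g^*_{t_0+t}\le g_t'$. The concatenation of $(g_t^*:t\le t_0)$ with $(g_t')$ belongs to $\cS(K_0)$, so $g_t'\le g^*_{t_0+t}$.

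For the remaining parts we may take $\cp(K_0)=0$.

(b) Write $K_t$ for the filled $t$-neighbourhood of $K_0$. For $x\in K_0$ and $|e|=1$, the function $t\mapsto g_t^*(x+te)$ is continuous and starts from $0$. Where it is positive, its upper right derivative is at most $|\nabla g_t^*|-|(\G_t^*)'|\le0$, by \eqref{SUP}. So it vanishes identically, and $K_t\sse K_t^*$.

For the converse we show that $(K_t)$ is a supersolution. By Lemma \ref{DIST}(c) and the maximum principle, $\|g_t-g_{t+h}\|\le\sqrt h$, so $(K_t)$ is a chain. Since $K_t+he\sse K_{t+h}$, we have $g_{t+h}(x)\le g_t(x-he)$ for all $|e|=1$. Hence, off $K_{t_2}$,
$$
g_{t_1}-g_{t_2}\ge\int_{t_1}^{t_2}|\nabla g_t|dt=\int_{t_1}^{t_2}e^{-g_t}|\G_t'|dt.
$$
On the curve $\{g_{t_2}=b\}$ this gives
$$
g_{t_1}-g_{t_2}\ge e^{-b-\sqrt{t_2-t_1}}\int_{t_1}^{t_2}|\G_t'|dt,
$$
and this inequality extends to $\{g_{t_2}\ge b\}$ by the maximum principle. Let $b\to0$ and sum over a fine partition to obtain \eqref{SUP}.

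(c) The cluster $K_1^*$ contains a neighbourhood of $0$. For $\z=1$ this follows from (b). For $\z<1$, use \eqref{MOD} and Lemma \ref{DIST}(b) to see that, for $t\le1$, the function $u(t)=g_t^*(x)$ decreases at rate at least $(e^{-2}(1-e^{-2u}))^\z$ while it is positive. It therefore reaches $0$ by time $1$ if $u(0)$ is small. So $r\DD\sse K_1^*\sse R\DD$ for some $0<r<R$. The discs of radius $(r^\z+\z t)^{1/\z}$ form a classical solution, which is minimal by Theorem \ref{EXIST}, and likewise for $R$. Hence, by (a),
$$
(r^\z+\z t)^{1/\z}\DD\sse K^*_{1+t}\sse(R^\z+\z t)^{1/\z}\DD
$$
for all $t\ge0$, which implies the claimed estimate.
\end{proof}

\end{document}
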